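\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\def\C{\mathbb{C}}
\def\E{\mathbb{E}}
\def\F{\mathbb{F}}
\def\K{\mathbb{K}}
\def\N{\mathbb{N}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\cR{\mathcal{R}}
\def\sH{\mathscr{H}}
\def\bs{\mathbf{s}}
\def\bt{\mathbf{t}}
\def\hh{\hat{h}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Gal}{Gal}

\title[Uniform boundedness for quadratic polynomials]{The $abc$ conjecture and uniform boundedness for quadratic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the $abc$ conjecture implies the uniform boundedness conjecture of Morton and Silverman, and the dynamical Lang conjecture, for quadratic polynomials. Over a given number field, any exponent below $17/16$ is enough. Vojta's form of $abc$ yields constants that depend only on the degree of the field. The proof follows a sequence of polynomials along an ultrafilter, and extracts $abc$ triples from the limiting non-Archimedean dynamics.
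\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The purpose of this paper is to deduce from the $abc$ conjecture a uniform bound on the number of rational preperiodic points of a quadratic polynomial.

\medskip

\noindent\emph{Rational preperiodic points.}

Any quadratic polynomial over a number field $K$ is conjugate over $K$ to $f_c(z)=z^2+c$ for some $c\in K$. Its canonical height $\hh_c=\lim_l 2^{-l}h\circ f_c^l$ vanishes exactly at the preperiodic points, and only finitely many of these lie in $K$. Morton and Silverman~\cite{MoSi94} conjectured that their number is bounded in terms of $[K:\Q]$ alone. The dynamical Lang conjecture~\cite[Conjecture~4.98]{Sil07} predicts that all other points of $K$ satisfy $\hh_c(x)\ge \varepsilon\max\{1,h(c)\}$, with $\varepsilon>0$ depending only on $K$.

Both conjectures are open for $K=\Q$. Rational cycles of length $4$ and $5$ were excluded by Morton~\cite{Mor98} and by Flynn, Poonen and Schaefer~\cite{FPS97}. Stoll~\cite{Sto08} excluded length $6$ under the Birch and Swinnerton-Dyer conjecture. Poonen~\cite{Poo98} showed that there are at most nine preperiodic points in $\Q\cup\{\infty\}$ if no cycle has length greater than $3$. The general bounds of Call and Goldstine~\cite{CG97}, Benedetto~\cite{Ben07} and Ingram~\cite{Ing09} depend on the number of primes of bad reduction.

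\medskip

\noindent\emph{Uniform results for other families.}

Looper~\cite{Loo21a} proved that the $abc$ conjecture for $K$ implies uniform boundedness over $K$ for $z^d+c$ when $d\ge5$. In lower degree, and later for all polynomials~\cite{Loo21b}, she assumed the $abcd$ conjecture. This is an inequality for sums of arbitrarily many terms, predicted by Vojta's conjecture in higher dimension and not known to follow from $abc$. Recently R.~Zhang~\cite{Zha26} obtained unconditional uniform bounds for the periodic points of $z^d+c$ when $d\ge4$, and when $d=3$ and $\sqrt{-3}\notin K$. For function fields we refer to~\cite{DP20,JX26}.

These works leave open whether $abc$ suffices in degree two. We show that it does.

\medskip

\noindent\emph{Statement of the results.}

For $u\in K\setminus\{0,1\}$, set
\[
\rad_K(u)=\frac1{[K:\Q]}\sum_{\mathfrak p}\log N\mathfrak p,
\qquad
d_K=\frac1{[K:\Q]}\log|\disc K|,
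\]
where $\mathfrak p$ ranges over the primes at which $u$ reduces to $0$, $1$ or $\infty$. Consider the following statements about a number field $K$ and an integer $D\ge1$.
\begin{itemize}
\item[$(abc)_K$] There exist $\theta<17/16$ and $C>0$ such that $h(u)\le\theta\rad_K(u)+C$ for all $u\in K\setminus\{0,1\}$.
\item[$(abc)_D$] There exist $\theta<17/16$ and $C>0$ such that $h(u)\le\theta\rad_K(u)+C(d_K+1)$ for all fields $K$ of degree at most $D$ and all $u\in K\setminus\{0,1\}$.
\end{itemize}
The $abc$ conjecture for $K$ asserts the first inequality for every $\theta>1$. Vojta's conjecture~\cite{Voj98} for the thrice punctured line asserts the second one for every $\theta>1$.

\begin{thm}\label{thm:main}
Let $K$ be a number field satisfying $(abc)_K$. There exist $B\ge1$ and $\varepsilon>0$ such that for every $c\in K$:
\begin{enumerate}
\item $f_c$ has at most $B$ preperiodic points in $K$;
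\item every other point $x\in K$ satisfies $\hh_c(x)\ge\varepsilon\max\{1,h(c)\}$.
\end{enumerate}
If $(abc)_D$ holds, then the same constants $B$ and $\varepsilon$ can be used for all number fields of degree at most $D$.
\end{thm}

This theorem is conditional, and we do not prove either conjecture outright. It follows from an unconditional statement, according to which any counterexample produces good $abc$ triples.

\begin{thm}\label{thm:triples}
For all $D\ge1$ and $\delta\in(0,1)$, there exist $B\ge1$ and $\varepsilon>0$ with the following property. Let $K$ be a number field of degree at most $D$, and let $c\in K$. Suppose that more than $B$ points $x\in K$ satisfy $\hh_c(x)\le\varepsilon\max\{1,h(c)\}$. Then $h(c)\ge1/\delta$, and there exist a subfield $K'\subset K$ and $u\in K'\setminus\{0,1\}$ such that
\[
h(u)\ge\Big(\frac{17}{32}-\delta\Big)h(c),\qquad
\rad_{K'}(u)\le\Big(\frac12+\delta\Big)h(c),\qquad
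d_{K'}\le\delta\,h(c).
\]
\end{thm}

\medskip

\noindent\emph{Passing to a non-Archimedean limit.}

Favre and Gong~\cite{FG24}, building on work of Luo~\cite{Luo22}, attach to a degenerating sequence of complex rational maps a single map over a non-Archimedean field. They raise the $n$-th absolute value to a power that compensates for the degeneration, and take a limit along an ultrafilter. Arithmetic uses of this construction appear in~\cite{LY26,GY26}.

We apply it to a sequence of counterexamples $(K_n,c_n)$ at all places at once, the exponent at $v$ being $2/\log|c_n|_v$. After this rescaling, every place where $c_n$ is large carries the same dynamics, whether it is Archimedean or not: the full shift on two symbols. The places form a probability space in the limit, and a point of small height acquires a random itinerary. The height of a cross-ratio of such points then becomes an expectation for the Bernoulli measure.

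\medskip

\noindent\emph{Comparison with previous approaches.}

The general plan is due to Looper~\cite{Loo21a,Loo21b}, and has its roots in~\cite{HS88,Ben07}. Small points equidistribute at the bad places, their differences are almost units at the good places, and one applies $abc$ to these differences. We add two ingredients.

The first is the choice of the triple. In units of $h(c)/2$, the radical of the cross-ratio of four small points is at most about $1$. Four unrelated points give a height of $20/21$, which is just too small. We use instead
\[
x,\qquad f_c(x),\qquad -f_c^2(x),\qquad f_c^3(x).
\]
The minus sign makes it unlikely that three of these points are close to each other, and raises the height to $17/16$.

The second is the estimate on the discriminant, which gives uniformity in the field. We prove it by applying the determinant method~\cite{BP89,HB02} to the pairs $(x,\sigma x)$, where $\sigma$ lies in an inertia group. This is in the spirit of the use of Weil restriction in~\cite{LY26}.

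\subsection*{Organization of the text}
In \S\ref{sec:local} we code the dynamics of $f_c$ at one place. In \S\ref{sec:small} we study small points along an ultrafilter and prove that their itineraries equidistribute. The cross-ratio is analyzed in \S\ref{sec:cross}, and the discriminant in \S\ref{sec:disc}. The two theorems are proved in \S\ref{sec:proofs}. A reader interested in a single number field may skip \S\ref{sec:disc}.

\subsection*{Notations}
\begin{itemize}
\item For a place $v$ of $K$, the absolute value $|\cdot|_v$ extends a standard one on $\Q$, and $\C_v$ is a completed algebraic closure of $K_v$.
\item $n_v=[K_v:\Q_v]/[K:\Q]$, so that $h(u)=\sum_v n_v\log^+|u|_v$.
\item $\delta_v=\log2$ if $v$ is Archimedean, and $\delta_v=0$ otherwise.
\item For finite $v$, $\varpi_v$ is the positive generator of $\log|K^\times|_v$. Thus $\rad_K(u)$ is the sum of $n_v\varpi_v$ over the finite places where $|u|_v\ne1$ or $|1-u|_v\ne1$.
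\item $\omega$ is a non-principal ultrafilter on $\N$. A property holds for almost all $n$ if it holds on a set belonging to $\omega$.
\end{itemize}

\section{Quadratic polynomials over a metrized field}\label{sec:local}

Let $(k,|\cdot|)$ be a metrized field and let $c=-\gamma^2$ with $\gamma\in k$. We write
\[
f(z)=z^2+c=(z-\gamma)(z+\gamma),\qquad \lambda=\tfrac12\log^+|c|.
\]
When $k=\C_v$ we add the index $v$ to the notation.

\subsection{Green functions and itineraries}
The Green function $G_v=\lim_l2^{-l}\log^+|f^l|_v$ is non-negative, even, and satisfies $G_v\circ f=2G_v$. Over a number field we have $\hh_c=\sum_vn_vG_v$, see~\cite[\S5.9]{Sil07}. For all $z\in\C_v$,
\begin{equation}\label{eq:green}
\log^+|z|_v\le G_v(z)+\lambda_v+\delta_v.
\end{equation}
Indeed, if $v$ is finite and $|z|_v>e^{\lambda_v}$, then $G_v(z)=\log|z|_v$. If $v$ is Archimedean and $|z|_v>2e^{\lambda_v}$, then $|f(z)|_v\ge\frac34|z|_v^2>|z|_v$, so that $G_v(z)\ge\log(\frac34|z|_v)$. In the remaining cases~\eqref{eq:green} is trivial.

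Set $s(z)=+1$ if $|z-\gamma|\le|z+\gamma|$, and $s(z)=-1$ otherwise. The \emph{itinerary} of $z$ is the sequence $\bs(z)=(s(f^l(z)))_{l\ge0}$. Given two sequences of signs, we denote by $\kappa_m$ the largest $l\le m$ such that their first $l$ terms agree. We write $\kappa_m(z,z')$ for $\kappa_m(\bs(z),\bs(z'))$.

\begin{defi}
Suppose $\lambda>0$, and let $m\ge0$. A point $z$ is \emph{$m$-trapped} if $\log|f^l(z)|\le\frac32\lambda$ for all $0\le l\le m+1$.
\end{defi}

By~\eqref{eq:green}, a point $z\in\C_v$ that is not $m$-trapped satisfies
\begin{equation}\label{eq:escape}
2^{m+1}G_v(z)\ge\tfrac12\lambda_v-\delta_v.
\end{equation}

\subsection{The non-Archimedean case}

\begin{lemma}\label{lem:na}
Suppose that $k$ is non-Archimedean, $|2|=1$ and $\lambda>0$. Let $z$ and $z'$ be $m$-trapped.
\begin{enumerate}
\item For $0\le l\le m$, the point $w=f^l(z)$ satisfies
\[|w-s(w)\gamma|<|w+s(w)\gamma|=|w|=e^\lambda.\]
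\item We have $\log|z-z'|\le(1-\kappa_m(z,z'))\lambda$.
\item If $0\le j\le m$ and $\log|y-z|\le(1-j)\lambda$, then $|f^l(y)|\le e^\lambda$ for $0\le l\le j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $|w^2+c|<|c|$, we have $|w|=|\gamma|=e^\lambda$. The two factors $w\pm\gamma$ have norm at most $e^\lambda$, they differ by $2\gamma$, and their product has norm less than $e^{2\lambda}$. Exactly one of them therefore has norm $e^\lambda$. This is (1).

If two points $w,w'$ as in (1) have the same sign, then $|w+w'|=|2\gamma|$, so that $|f(w)-f(w')|=e^\lambda|w-w'|$. With $\kappa=\kappa_m(z,z')$ we get $e^{\kappa\lambda}|z-z'|=|f^\kappa(z)-f^\kappa(z')|\le e^\lambda$. This is (2).

Finally, $f$ multiplies distances by at most $e^\lambda$ on the disk $\{|\cdot|\le e^\lambda\}$. By induction, $\log|f^l(y)-f^l(z)|\le(1-j+l)\lambda$ for $l\le j$, and (3) follows.
\end{proof}

\subsection{Archimedean and dyadic places}
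The remaining places are handled by the limiting procedure of~\cite[\S3]{FG24}.

\begin{prop}\label{prop:hybrid}
For all $m\ge0$ and $\eta>0$ there exists $\Lambda>0$ with the following property. Let $v$ be any place and $c\in\C_v$. Suppose that $\lambda_v>0$, and that $\lambda_v\ge\Lambda$ if $v\mid2\infty$. Then any $m$-trapped points $z,z'\in\C_v$ satisfy $s(-f^l(z))=-s(f^l(z))$ for $l\le m$, and
\[
\log|z-z'|_v\le(1-\kappa_m(z,z')+\eta)\lambda_v.
\]
\end{prop}

\begin{proof}
If $v\nmid2\infty$ this is Lemma~\ref{lem:na}. Suppose that the statement fails at the other places. We get fields $k_n\in\{\C,\C_2\}$ and counterexamples $(\gamma_n,z_n,z'_n)$ in $k_n$ with $\lambda_n\to\infty$. Set $\epsilon_n=1/\lambda_n$, and consider the ring
\[
A^\epsilon=\Big\{(a_n)\in\prod_nk_n:\ \sup_n|a_n|^{\epsilon_n}<\infty\Big\}
\]
with the multiplicative seminorm $|a|_\omega=\lim_\omega|a_n|^{\epsilon_n}$. Let $\sH(\omega)$ be the fraction field of its quotient by the kernel of $|\cdot|_\omega$. Since $\epsilon_n\to0$, this field is non-Archimedean and $|2|_\omega=1$.

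Our three sequences define $\gamma,z,z'\in\sH(\omega)$. We have $|\gamma|_\omega=e$, and $z,z'$ are $m$-trapped for the polynomial $w^2-\gamma^2$. The strict inequalities in Lemma~\ref{lem:na}(1) hold at level $n$ for almost all $n$. For these $n$, the first assertion holds for $z_n$, and $\kappa_m(z_n,z'_n)=\kappa_m(z,z')$. By Lemma~\ref{lem:na}(2),
\[
\lim_\omega\epsilon_n\log|z_n-z'_n|\le1-\kappa_m(z,z').
\]
The second assertion thus also holds for almost all $n$, a contradiction.
\end{proof}

\section{Small points along an ultrafilter}\label{sec:small}

\subsection{The setting}\label{sec:setting}
Let $K_n\subset\overline\Q$ be number fields of degree at most $D$, and let $c_n\in K_n$. We set
\[
H_n=\tfrac12h(c_n)=\sum_vn_v\lambda_v,
\]
and assume that $\lim_\omega H_n=\infty$. We write $o(H)$ for any real sequence $a_n$ with $\lim_\omega a_n/H_n=0$. The index $n$ will often be dropped.

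The ultraproduct $\K=\prod_\omega K_n$ is a field containing $c=(c_n)$. A point $x=(x_n)\in\K$ is \emph{small} if $\hh_{c_n}(x_n)=o(H)$. The set of small points is stable under $f$ and under $x\mapsto-x$. Until the end of \S\ref{sec:disc}, we assume that it is infinite.

Let $S_n$ be the set of places $v$ of $K_n$ such that either $v\nmid2\infty$ and $\lambda_v>0$, or $v\mid2\infty$ and $\lambda_v\ge\sqrt{H_n}$. For given $m$ and $\eta$, and for almost all $n$, Proposition~\ref{prop:hybrid} applies at every place of $S_n$. Moreover
\begin{equation}\label{eq:outside}
\sum_{v\notin S_n}n_v\lambda_v\le2\sqrt{H_n}=o(H).
\end{equation}
For a uniformly bounded sequence $\phi$ of functions $\phi_n\colon S_n\to\mathbb R$, we set
\[
\E[\phi]=\lim_\omega\frac1{H_n}\sum_{v\in S_n}n_v\lambda_v\,\phi_n(v).
\]
This is a positive linear functional with $\E[1]=1$. We choose a square root of $-c_n$ at each place of $S_n$, so that the itinerary of a point of $\K$ becomes a function of the place.

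If $x$ is small, then~\eqref{eq:escape} shows that for every $m$,
\begin{equation}\label{eq:untrapped}
\sum_{\substack{v\in S_n\\ x\text{ not }m\text{-trapped at }v}}n_v\lambda_v=o(H).
\end{equation}

\subsection{Differences of small points}
Let $x\ne y$ be small points and $m\ge1$. We measure the gap between $\log|x-y|_v$ and the value predicted by the itineraries by setting
\[
r_v(x,y)=
\begin{cases}
\log|x-y|_v-(1-\kappa_m(x,y))\lambda_v&\text{if }v\in S_n,\\
\log|x-y|_v&\text{otherwise.}
\end{cases}
\]

\begin{prop}\label{prop:diff}
We have
\[
\lim_\omega\frac1{H_n}\sum_vn_v\,|r_v(x,y)|=1-\E[\kappa_m(x,y)].
\]
In particular $\E[\kappa_m(x,y)]\le1$.
\end{prop}

\begin{proof}
The product formula gives $\lim_\omega H_n^{-1}\sum_vn_vr_v=\E[\kappa_m(x,y)]-1$. As $|r_v|=2r_v^+-r_v$, it remains to check that $\sum_vn_vr_v^+=o(H)$.

Fix $\eta>0$. At the places of $S_n$ where $x$ and $y$ are both $m$-trapped, Proposition~\ref{prop:hybrid} gives $r_v\le\eta\lambda_v$ for almost all $n$. These places contribute at most $\eta H$. At any other place,~\eqref{eq:green} gives
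\[
r_v^+\le G_v(x)+G_v(y)+m\lambda_v+2\delta_v.
\]
These places contribute $o(H)$, by~\eqref{eq:outside}, \eqref{eq:untrapped} and the smallness of $x$ and $y$. We conclude by letting $\eta\to0$.
\end{proof}

\subsection{Equidistribution of itineraries}
Denote by $\beta$ the uniform Bernoulli measure on $\{\pm1\}^\N$.

\begin{prop}\label{prop:equi}
Let $x^{(1)},x^{(2)},\dots$ be distinct small points. For any function $\phi$ on $\{\pm1\}^\N$ that depends on finitely many coordinates,
\[
\lim_{N\to\infty}\frac1N\sum_{i=1}^N\E\big[\phi(\bs(x^{(i)}))\big]=\int\phi\,d\beta.
\]
\end{prop}

\begin{proof}
For a word $w$ of length $|w|=l$ and a place $v\in S_n$, let $p_w(v)$ be the proportion of the indices $i\le N$ such that the itinerary of $x^{(i)}$ at $v$ starts with $w$. For every $m\geq1$,
\begin{align*}
\frac1{N^2}\sum_{i,j\le N}\kappa_m(x^{(i)},x^{(j)})
&=\sum_{l=1}^m\sum_{|w|=l}p_w^2\\
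&=1-2^{-m}+\sum_{l=1}^m\sum_{|w|=l}(p_w-2^{-l})^2.
\end{align*}
By Proposition~\ref{prop:diff}, the expectation of the left hand side is at most $1+m/N$. Hence $\E[(p_w-2^{-l})^2]\le2^{-m}+m/N$ whenever $m\ge l$. Letting $N\to\infty$ and then $m\to\infty$, the Cauchy--Schwarz inequality shows that $\E[p_w]\to2^{-l}$. The result follows by linearity.
\end{proof}

\section{A cross-ratio along an orbit}\label{sec:cross}

\subsection{A computation on the shift}
To $\bs=(s_0,s_1,\dots)\in\{\pm1\}^\N$ we attach the four sequences
\begin{align*}
\bt_0&=(s_0,s_1,s_2,\dots),&\bt_1&=(s_1,s_2,s_3,\dots),\\
\bt_2&=(-s_2,s_3,s_4,\dots),&\bt_3&=(s_3,s_4,s_5,\dots).
\end{align*}
Fix $m\ge1$, write $\kappa_{ij}=\kappa_m(\bt_i,\bt_j)$, and set
\[
\mu(\bs)=\min\{\kappa_{01}+\kappa_{23},\ \kappa_{02}+\kappa_{13},\ \kappa_{03}+\kappa_{12}\}.
\]

\begin{lemma}\label{lem:shift}
We have $\int\kappa_{ij}\,d\beta=1-2^{-m}$ for $i<j$, and $\int\mu\,d\beta\le15/16$.
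\end{lemma}

\begin{proof}
Say that some sequences \emph{agree at depth $l$} if they have the same first $l$ terms. For $\bt_i$ and $\bt_j$ with $i<j$, this amounts to $l$ equations which determine $s_j,\dots,s_{j+l-1}$ in turn. It has probability $2^{-l}$, and summing over $1\le l\le m$ gives the first claim.

Let $\mu_l$ be equal to $2$ if all four sequences agree at depth $l$, to $1$ if exactly three of them do, and to $0$ otherwise. Each of the three sums defining $\mu$ counts, over all depths $1\le l\le m$, the agreeing pairs in one perfect matching of $\{0,1,2,3\}$. A depth with $\mu_l>0$ contributes $\mu_l$ to every sum. From the first depth with $\mu_l=0$ on, all agreeing pairs belong to one and the same matching. Therefore
\[
\mu=\mu_1+\dots+\mu_m.
\]

The first terms $s_0,s_1,-s_2,s_3$ are independent, so $\int\mu_1\,d\beta=2\cdot\frac18+\frac12=\frac34$. For $l\ge2$, we examine the four triples of indices.
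\begin{itemize}
\item $\{0,1,2\}$. Agreement at depth $2$ requires $s_1=-s_2$ and $s_1=s_2$, which is impossible.
\item $\{1,2,3\}$. It requires $-s_2=s_3$ and $s_2=s_3$, which is also impossible.
\item $\{0,2,3\}$. Agreement at depth $2$ means $s_0=-s_2=s_3$ and $s_1=s_3=s_4$, and has probability $1/16$. Depth $3$ would add $s_2=s_4$, which is impossible.
\item $\{0,1,3\}$. Agreement at depth $l\ge2$ means $s_0=s_1=\dots=s_{l+2}$, and has probability $2^{-l-2}$. These probabilities add up to $1/8$.
\end{itemize}
In particular the four sequences never agree at a depth $l\ge2$. We obtain
\[
\int\mu\,d\beta\le\frac34+\frac1{16}+\frac18=\frac{15}{16}.\qedhere
\]
\end{proof}

\begin{rmk}
For four independent sequences, the integral of $\mu$ tends to $\sum_{l\ge1}(4\cdot4^{-l}-2\cdot8^{-l})=22/21$ as $m\to\infty$. The argument below needs a value less than $1$.
\end{rmk}

\subsection{Construction of the triple}

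\begin{prop}\label{prop:triple}
In the setting of \S\ref{sec:setting}, for any $\delta\in(0,1)$ there exists $u=(u_n)\in\K\setminus\{0,1\}$ such that for almost all $n$,
\[
h(u_n)\ge\Big(\frac{17}{16}-2\delta\Big)H_n
\quad\text{and}\quad
\rad_{K_n}(u_n)\le(1+2\delta)H_n.
\]
\end{prop}

\begin{proof}
Choose $m$ such that $6\cdot2^{-m}<\delta^2$. For a small point $x$, the points
\[
z_0=x,\qquad z_1=f(x),\qquad z_2=-f^2(x),\qquad z_3=f^3(x)
\]
are small. They are polynomials in $x$ of distinct degrees, so they are distinct for all but finitely many $x$, which we discard.

\smallskip
\noindent\emph{Step 1: the choice of $x$.}
At a place of $S_n$ where $x$ is $2$-trapped, the itinerary of $z_i$ is the sequence $\bt_i$ attached to $\bs(x)$, by Proposition~\ref{prop:hybrid}. By~\eqref{eq:untrapped}, the other places do not affect expectations. Set
\[
a(x)=\sum_{i<j}\big(1-\E[\kappa_m(z_i,z_j)]\big),\qquad b(x)=\E[\mu(\bs(x))].
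\]
Both numbers are non-negative. Consider their averages over the first $N$ terms of a sequence of distinct small points. By Proposition~\ref{prop:equi} and Lemma~\ref{lem:shift}, these averages tend to $6\cdot2^{-m}$ and to a number at most $15/16$, respectively. We may thus fix $x$ such that $b(x)+a(x)/\delta\le15/16+\delta$. Then
\begin{equation}\label{eq:ab}
a(x)<2\delta\quad\text{and}\quad a(x)+b(x)\le\frac{15}{16}+\delta.
\end{equation}
Write $\rho_v=\sum_{i<j}|r_v(z_i,z_j)|$. Proposition~\ref{prop:diff} gives
\begin{equation}\label{eq:rho}
\sum_vn_v\rho_v=a(x)H+o(H).
\end{equation}
The three products
\[
A_1=(z_0-z_1)(z_2-z_3),\quad A_2=(z_0-z_2)(z_3-z_1),\quad A_3=(z_0-z_3)(z_1-z_2)
\]
are non-zero and add up to $0$. We set $u=-A_1/A_2$, so that $1-u=-A_3/A_2$.

\smallskip
\noindent\emph{Step 2: the height.}
For $v\notin S_n$, we have $\log\max_i|A_i|_v\ge-\rho_v$. For $v\in S_n$, we have
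\[
\log\max_i|A_i|_v\ge(2-\mu_v)\lambda_v-\rho_v,
\]
where $\mu_v$ is the minimum defining $\mu$, computed with the itineraries of $z_0,\dots,z_3$ at $v$. Its expectation is $b(x)$. Summing over all places and using~\eqref{eq:rho}, we get
\[
h(u)+\log2\ge\sum_vn_v\log\max_i|A_i|_v\ge\big(2-b(x)-a(x)\big)H+o(H).
\]
By~\eqref{eq:ab}, the right hand side is at least $(17/16-\delta)H+o(H)$.

\smallskip
\noindent\emph{Step 3: the radical.}
The places above $2$ contribute at most $\log2$. Let $v\nmid2\infty$ be a place that occurs in $\rad_K(u)$.

If $v\notin S_n$, one of the differences $z_i-z_j$ is not a unit at $v$, so $\varpi_v\le\rho_v$. If $v\in S_n$, then $2\lambda_v=\log|c|_v$ is a positive multiple of $\varpi_v$, so $\varpi_v\le2\lambda_v$. If moreover $x$ is $0$-trapped at $v$, then $\lambda_v=\log|x|_v$ by Lemma~\ref{lem:na}(1), and we get the better bound $\varpi_v\le\lambda_v$. Together with~\eqref{eq:untrapped} and~\eqref{eq:rho}, this yields
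\[
\rad_K(u)\le(1+a(x))H+o(H).
\]
We conclude using~\eqref{eq:ab}.
\end{proof}

\section{The discriminant of the field of definition}\label{sec:disc}

We say that $(K_n)$ is \emph{minimal} if there is no sequence of proper subfields $K'_n\subsetneq K_n$ containing $c_n$, defined for almost all $n$, whose ultraproduct contains infinitely many small points. This section is devoted to the following result.

\begin{prop}\label{prop:disc}
If $(K_n)$ is minimal, then $d_{K_n}=o(H)$.
\end{prop}

\subsection{Periodic curves}
We use two known facts about complex polynomials.

The first is due to Medvedev and Scanlon~\cite[Proposition~2.34]{MeSc14}. Let $P,Q$ be polynomials of degree at least $2$, not conjugate to a monomial or, up to sign, to a Chebyshev polynomial. Let $C\subset\C^2$ be an irreducible curve invariant under $(P,Q)$, which is neither vertical nor horizontal. Then $C$ is the image of a polynomial map $(\pi,\rho)\colon\C\to\C^2$, and there is a polynomial $\Phi$ with $P\circ\pi=\pi\circ\Phi$ and $Q\circ\rho=\rho\circ\Phi$.

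The second is Engstrom's theorem~\cite{Eng41}. If non-constant polynomials satisfy $P\circ Q=P'\circ Q'$ and $\deg P$ divides $\deg P'$, then $P'=P\circ U$ for some polynomial $U$.

The next lemma is a special case of the classification in~\cite{MeSc14}. We include the short deduction.

\begin{lemma}\label{lem:curves}
Let $c,c'\in\C$ be transcendental, and set $f=f_c$ and $g=f_{c'}$. Let $C\subset\C^2$ be an irreducible curve, neither vertical nor horizontal, which is periodic under $(f,g)$. Then $c=c'$, and $C$ has equation $y=f^k(x)$ or $x=f^k(y)$ for some $k\ge0$.
\end{lemma}

\begin{proof}
The critical point $0$ has infinite orbit under $f$ and under $g$, so the first fact applies to $(f^r,g^r)$, where $r$ is the period of $C$. We get $\pi,\rho,\Phi$ as above, with $\deg\Phi=2^r$.

If $\deg\pi$ is even, Engstrom's theorem gives $\pi=f\circ\pi_1$. Then $f^r\circ\pi_1=\pm\pi_1\circ\Phi$, and we can remove the sign by replacing $\pi_1$ with $\pm\pi_1$. Repeating this, we write $\pi=f^k\circ\pi_0$, where $\pi_0$ has odd degree $q$ and $f^r\circ\pi_0=\pi_0\circ\Phi$.

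We claim that $q=1$. For $l\ge1$, the curve $f^{rl}(a)=\pi_0(t)$ is irreducible, because $2^{rl}$ and $q$ are coprime. It is therefore the image of $(\pi_0,\Phi^l)$. Take a point $(a,t)=(\pi_0(\tau),\Phi^l(\tau))$ on this curve such that $a$ is not a critical value of $\pi_0$. Comparing local degrees at $\tau$ in $f^{rl}\circ\pi_0=\pi_0\circ\Phi^l$, we see that $\deg_t\pi_0$ divides $\deg_af^{rl}$.

Now fix $t$. If $\pi_0(t)\ne c$, one of the two preimages of $\pi_0(t)$ under $f$ lies outside the orbit of $0$, since this orbit is infinite. Hence $\pi_0(t)$ has at least $2^{rl-1}$ preimages $a$ under $f^{rl}$ of local degree $1$. If $\pi_0(t)=c$, it has $2^{rl-1}$ preimages of local degree $2$. For large $l$, one of these points $a$ is not a critical value of $\pi_0$. It follows that all $q-1$ critical points of $\pi_0$ are simple and lie above $c$. Thus $2(q-1)\le q$, and $q=1$.

In the same way $\rho=g^{k'}\circ\rho_0$ with $\rho_0$ affine. After a change of parameter, we have $\pi_0=\mathrm{id}$, $\Phi=f^r$ and $g^r\circ\rho_0=\rho_0\circ f^r$. Since $f^r(z)=z^{2^r}+2^{r-1}c\,z^{2^r-2}+\cdots$, comparing the three leading coefficients gives $\rho_0(z)=\alpha z$ and $c'=\alpha^2c$. By Engstrom's theorem, $\alpha f=g\circ U$ with $U$ affine, and comparing critical values gives $c'=\alpha c$. Hence $\alpha=1$ and $c=c'$. The curve $C$ is the image of $(f^k,f^{k'})$, as required.
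\end{proof}

\subsection{Conjugates of small points}
Let $L_n$ be the Galois closure of $K_n$ over $\Q$. The ultrapower $\F=\prod_\omega\overline\Q$ is algebraically closed, of characteristic zero and of the cardinality of the continuum. It is thus isomorphic to $\C$. A sequence $\sigma=(\sigma_n)$ with $\sigma_n\in\Gal(L_n/\Q)$ acts on $\prod_\omega L_n\subset\F$, and $\sigma^{D!}=\mathrm{id}$. Since $\lim_\omega h(c_n)=\infty$, both $c$ and $\sigma c$ are transcendental over $\Q$. We write $g(z)=z^2+\sigma c$.

\begin{lemma}\label{lem:dense}
Suppose that $(K_n)$ is minimal and that $\sigma_n|_{K_n}\ne\mathrm{id}$ for almost all $n$. Then the pairs $(x,\sigma x)$, where $x\in\K$ is small, are Zariski dense in $\F^2$.
\end{lemma}

\begin{proof}
These pairs form an infinite set, stable under $(f,g)$. Suppose that its closure is not $\F^2$. Each one-dimensional component of the closure contains infinitely many pairs, so it is neither vertical nor horizontal. The finite map $(f,g)$ sends these components to one another, hence one of them, say $C$, is periodic.

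By Lemma~\ref{lem:curves}, we have $\sigma c=c$, and $C$ has equation $y=f^k(x)$ or $x=f^k(y)$. In both cases every pair $(x,\sigma x)\in C$ satisfies $f^{kD!}(x)=x$. As there are infinitely many of them, $k=0$. The proper subfields $\{z\in K_n:\sigma_nz=z\}$ then contradict minimality.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:disc}}
We may assume that $K_n\ne\Q$. For $\sigma\in\Gal(L_n/\Q)$, let $\cR(\sigma)$ be the set of places $w\nmid2\infty$ of $L_n$ whose inertia group contains $\sigma$. Among the elements that act non-trivially on $K_n$, choose $\sigma_n$ so as to maximize
\[
R_n=\sum_{w\in\cR(\sigma_n)}n_w\varpi_w.
\]
An odd prime $p$ that ramifies in $K_n$ lies below some $w\in\cR(\sigma)$ with $\sigma|_{K_n}\ne\mathrm{id}$, and $n_w\varpi_w\ge(\log p)/D!$. The exponent of any prime in $\disc K_n$ is bounded in terms of $D$, see~\cite[\S B.2]{BG06}. Hence $d_{K_n}\le C_D(R_n+1)$, and it suffices to show that $R_n=o(H)$.

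Fix an even integer $j\ge4$, and set
\[
N=2^j,\qquad M=N(N+1)/2,\qquad t=\sqrt N/4.
\]
By Lemma~\ref{lem:dense}, there exist small points $x_1,\dots,x_M$ such that, with $y_i=\sigma x_i$,
\[
\Delta=\det\big(x_i^ay_i^b\big)\ne0.
\]
Here the rows are indexed by $i$, and the columns by the $M$ pairs of integers $a,b\ge0$ with $a+b<N$. We estimate $\Delta$ at each place $w$ of $L_n$. A prime on $G_w$ or $\lambda_w$ refers to the polynomial $g$.

\smallskip
\noindent\emph{Step 1: a bound at all places.}
We use a basis adapted to the dynamics, as in~\cite{Bak06}. For $a=\sum_{l<j}a_l2^l$ with $a_l\in\{0,1\}$, set $P_a=\prod_l(f^l)^{a_l}$, and define $Q_a$ in the same way from $g$. These polynomials are monic of degree $a$, so $\Delta=\det(P_a(x_i)Q_b(y_i))$. By~\eqref{eq:green}, we have $\log|P_a(z)|_w\le NG_w(z)+j(\lambda_w+\delta_w)$. Therefore $\log|\Delta|_w\le U_w$, where
\[
U_w=N\sum_i\big(G_w(x_i)+G'_w(y_i)\big)+Mj(\lambda_w+\lambda'_w)+C_j\delta_w\ge0
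\]
for a constant $C_j$. Heights are Galois invariant and the $x_i$ are small, so
\begin{equation}\label{eq:U}
\sum_wn_wU_w=2MjH+o(H).
\end{equation}

Call a place $w\in\cR(\sigma)$ \emph{regular} in either of the following cases:
\begin{itemize}
\item $\lambda_w=0$ and all the $x_i$ are integral at $w$;
\item $\lambda_w>0$ and all the $x_i$ are $(j+1)$-trapped at $w$.
\end{itemize}
At the other places of $\cR(\sigma)$, some $x_i$ satisfies $\varpi_w\le2^{j+4}G_w(x_i)$. This is clear when $\lambda_w=0$, and follows from~\eqref{eq:escape} and $\varpi_w\le2\lambda_w$ otherwise. These places thus contribute $o(H)$ to $R_n$. We claim that at every regular place,
\begin{equation}\label{eq:gain}
\log|\Delta|_w\le U_w-\tfrac12tM\varpi_w.
\end{equation}

\smallskip
\noindent\emph{Step 2: regular places with $\lambda_w=0$.}
Since $\sigma$ lies in the inertia group, $\log|y_i-x_i|_w\le-\varpi_w$. We also have $\Delta=\det(x_i^a(y_i-x_i)^b)$. The exponents $b$ add up to $M(N-1)/3\ge tM/2$, which proves~\eqref{eq:gain}.

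\smallskip
\noindent\emph{Step 3: regular places with $\lambda_w>0$.}
The automorphism $\sigma$ preserves $|\cdot|_w$. Hence $\lambda'_w=\lambda_w$, which we denote by $\lambda$, and the $y_i$ are $(j+1)$-trapped for $g$. Moreover $\lambda=\log|x_1|_w\ge\varpi_w$.

Sort the indices $i$ according to the first $j+1$ terms of the itinerary of $x_i$. This gives at most $2N$ classes. In each class choose a pair $(x_*,y_*)$ among the $(x_i,y_i)$. By Lemma~\ref{lem:na}(2), for all $i$ in this class,
\[
|y_i-y_*|_w=|x_i-x_*|_w\le e^{-j\lambda}.
\]
By Lemma~\ref{lem:na}(3), $|P_a(x)Q_b(y)|_w\le e^{2j\lambda}$ on the closed bidisk of radius $e^{(1-j)\lambda}$ about $(x_*,y_*)$ in $\C_w^2$. Taylor's formula and the Cauchy inequalities then express the $i$-th row of the matrix $(P_a(x_i)Q_b(y_i))$ as a finite sum
\[
\sum_{p,q\ge0}(x_i-x_*)^p(y_i-y_*)^q\,V_{*,p,q}.
\]
The vector $V_{*,p,q}$ depends only on the class and on $(p,q)$, and the term of index $(p,q)$ has sup norm at most $e^{(2j-p-q)\lambda}$.

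Expand $\Delta$ by multilinearity. A non-zero term involves $M$ distinct triples $(*,p,q)$. At most $Nt(t+1)\le N^2/8\le M/2$ triples have $p+q<t$. By the ultrametric inequality,
\[
\log|\Delta|_w\le2Mj\lambda-\tfrac12tM\lambda\le U_w-\tfrac12tM\varpi_w,
\]
which is~\eqref{eq:gain}.

\smallskip
\noindent\emph{Step 4: conclusion.}
The product formula for $\Delta$, together with~\eqref{eq:U} and~\eqref{eq:gain}, gives
\[
0\le2MjH-\tfrac12tMR_n+o(H).
\]
Thus $\lim_\omega R_n/H_n\le4j/t=16j\,2^{-j/2}$. Letting $j\to\infty$ completes the proof.\qed

\section{Proof of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:triples}]
Suppose that the statement fails for some $D$ and $\delta$. For each $n\ge1$ we get a pair $(K_n,c_n)$ that violates the conclusion, although $K_n$ contains more than $n$ points with $\hh_{c_n}(x)\le\max\{1,h(c_n)\}/n$.

We have $\lim_\omega h(c_n)=\infty$. Otherwise, by Northcott's theorem, $c_n$ would take the same value $c$ for almost all $n$. There would then be infinitely many points of degree at most $D$ with $\hh_c\le1$, contradicting Northcott's theorem again. In particular $h(c_n)\ge1/\delta$ for almost all $n$, and we are in the setting of \S\ref{sec:setting}, with infinitely many small points.

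Consider the sequences of subfields $K'_n\subset K_n$ that contain $c_n$ and whose ultraproduct contains infinitely many small points. Choose one for which $\lim_\omega[K'_n:\Q]$ is least. It is minimal, so $d_{K'_n}\le\delta h(c_n)$ for almost all $n$ by Proposition~\ref{prop:disc}. Since $h(c_n)=2H_n$, Proposition~\ref{prop:triple} applied to $(K'_n)$ provides $u_n\in K'_n$ satisfying the two other inequalities for almost all $n$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\theta$ and $C$ be given by $(abc)_K$ or by $(abc)_D$, and set $D=[K:\Q]$ in the first case. We may assume $\theta>0$. As $\theta<17/16$, we can choose $\delta\in(0,1)$ such that
\[
\frac{17}{32}-\delta>\theta\Big(\frac12+\delta\Big)+2C\delta.
\]
Let $B$ and $\varepsilon_0$ be the constants given by Theorem~\ref{thm:triples}, with $B$ an integer.

Suppose that for some $c\in K$, more than $B$ points of $K$ satisfy $\hh_c\le\varepsilon_0\max\{1,h(c)\}$. Take $K'$ and $u$ as in Theorem~\ref{thm:triples}. Since $\rad_K(u)\le\rad_{K'}(u)$, either hypothesis gives
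\[
h(u)\le\theta\rad_{K'}(u)+C(d_{K'}+1)\le\Big(\theta\Big(\frac12+\delta\Big)+2C\delta\Big)h(c).
\]
This contradicts $h(u)\ge(17/32-\delta)h(c)$. There are thus at most $B$ such points, which proves~(1).

If $x\in K$ is not preperiodic, the $B+1$ points $x,f_c(x),\dots,f_c^B(x)$ are distinct, and their canonical heights are at most $2^B\hh_c(x)$. Hence (2) holds with $\varepsilon=2^{-B}\varepsilon_0$. Under $(abc)_D$, all these constants depend only on $D$.
\end{proof}

\end{document}
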